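\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{algo}{Algorithm}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathrm{E}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\Ce}{\mathcal{C}}

\begin{document}
\title{\textbf{Generic Efficiency Bounds for Regression Discontinuity\\ Designs and Other Convex Models}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Covariate adjustments for regression discontinuity designs (RDDs) and regression kink designs (RKDs) are usually ranked against one another, because the semiparametric efficiency bound does not apply to estimands that converge more slowly than root-$n$. This paper provides an efficiency bound with an exact constant for general convex models of independent observations. For a bounded linear estimand, the shortest honest equal-tailed confidence interval that tolerates $k$ outliers has length equal to a Hellinger modulus of continuity, up to a factor $1+O(k^{-1/2})$. This holds uniformly over sample sizes and dominated convex models. When the modulus is insensitive to a bounded number of outliers, the formula is asymptotically exact with $k=0$, and the modulus determines the minimax mean squared error up to the Gaussian factor $1.25$. A single interval attains the local bound at all distributions simultaneously. As an application, we obtain efficient covariate-adjusted intervals for mean, quantile, fuzzy, and kink designs under general convex smoothness and balance restrictions.
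\end{abstract}

\section{Introduction}

Empirical researchers routinely use predetermined covariates to sharpen estimates from RDDs and RKDs. Calonico, Cattaneo, Farrell, and Titiunik (2019) enter them linearly in the local regression. Noack, Olma, and Rothe (2021) subtract an estimated nonlinear function of them. Ma, Sasaki, and Yu (2026, MSY) reweight the local objective function, which accommodates nonlinear estimands and yields a further gain for derivatives. Each method is justified by showing that its asymptotic variance is no larger than that of certain rivals. Such comparisons do not tell us where the gains end. In root-$n$ problems, the H\'ajek--Le Cam theory answers that question. For estimands defined at a cutoff, its variance bound is infinite, and the value of covariate balance depends on the smoothness assumptions that accompany it.

This paper develops an efficiency theory that covers such estimands. We do not commit to one estimand or one smoothness class. We use only the fact that the usual assumptions are \emph{convex}: derivative bounds, moment bounds, monotonicity, and covariate balance in levels or derivatives all survive when two data-generating processes are mixed. The theory therefore applies equally to density estimation, deconvolution, mixture models, and interval censoring.

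The results come in three parts. First, we determine the shortest honest confidence interval (CI) for a linear estimand. If the CI must tolerate $k$ outliers, its optimal length equals a Hellinger modulus of continuity up to a factor $1+O(k^{-1/2})$ (Theorem \ref{thm:finite}). The implied constant depends only on the confidence level. The outlier allowance can be dropped when it does not affect the modulus to first order (Theorem \ref{thm:asy}). Second, under the same condition, an explicit formula gives the minimax mean squared error (MSE) within a factor $1.25$ (Theorem \ref{thm:mse}). Third, the bound can be attained locally. One CI, honest over the entire model, is asymptotically as short as the best CI that is honest only on a shrinking neighborhood of the truth (Theorem \ref{thm:local}). This result extends to nonlinear estimands, and we apply it to RDDs and RKDs with covariates (Theorem \ref{thm:rdd}).

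The modulus of continuity has a long history. In Gaussian models with known variance, Donoho (1994) and Armstrong and Koles\'ar (2018) obtain the sharp results of which ours are the counterparts. Outside Gaussian models, Donoho and Liu (1991a) show that the Hellinger modulus determines rates of convergence, and Donoho and Liu (1991b) obtain the MSE within 25\% for three density estimation problems. The general results known to us leave larger gaps. Juditsky and Nemirovski (2009) determine the length of 95\% intervals within a factor $4.58$, and Polyanskiy and Wu (2019) determine the MSE within a factor $(1+\sqrt e)^2\approx7$. These bounds are nonasymptotic and need no condition on outliers. Under our condition, the factor for intervals falls to $1$ for equal-tailed and one-sided CIs and below $1.2$ for unrestricted 95\% CIs, and the factor for the MSE falls to $1.25$. Van Parys and Zwart (2026) obtain sharp large-deviation exponents and high-confidence constants for means over moment classes.

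Several ingredients come from earlier work. We construct additive statistics through a minimax theorem, as do Juditsky and Nemirovski (2009) and Polyanskiy and Wu (2019). Clipped likelihood ratios and the overshoot--undershoot criterion go back to Huber (1965, 1968) and Rieder (1980), who treat neighborhoods of simple hypotheses and parametric families. Ignatiadis and Wager (2022) combine data-driven localization with affine minimax estimators, and our random grid is the rounding device of Impagliazzo, Lei, Pitassi, and Sorrell (2022). The main new step is to show that a small outlier allowance makes the hardest subproblem of \emph{every} convex model approximately Gaussian, and that one statistic then attains the Gaussian bound even though its variance changes across the model. The supplement that follows the references contains all proofs.

\bigskip
\noindent\textbf{Notation.} Sums over $i$ run from $1$ to $n$. We write $x_+=\max\{x,0\}$ and $x\wedge y=\min\{x,y\}$. The standard normal distribution function and density are $\Phi$ and $\phi$. Fix error probabilities $\alpha_0,\alpha_1\in(0,1/2)$, and let
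\[
z_j=\Phi^{-1}(1-\alpha_j),\qquad \delta=z_0+z_1 .
\]
The symbols $C$ and $\eta_0$ denote positive constants that depend only on $(\alpha_0,\alpha_1)$ and may change between statements.

\section{Generic efficiency framework}

Let $W_1,\dots,W_n$ be independent. A \emph{law} is a vector $P=(P_1,\dots,P_n)$ of marginal distributions, which we identify with the product measure. Laws are mixed coordinate by coordinate. Every marginal $P_i$ considered below has a density $p_i$ with respect to one fixed $\sigma$-finite measure $m$. A model assigns a law $P_f$ to each parameter $f\in\F$, and the estimand is $\theta(f)$.

\begin{assumption}\label{as:convex}
(i) $\F$ is a convex subset of a real vector space, and $f\mapsto P_f$ is affine. (ii) $\theta:\F\to\mathbb R$ is affine, bounded, and not constant.
\end{assumption}

In an i.i.d.\ model, $f$ is the common distribution or a mixing distribution. In an RDD, we condition on the scores $X_1,\dots,X_n$. Then $W_i$ collects the outcome, treatment, and covariates, $f$ is their conditional density given the score, and $P_{f,i}$ has density $f(\cdot\mid X_i)$. The jump and the kink of a conditional mean are affine in $f$. The estimand need not be identified. Part (ii) is relaxed in Section \ref{sec:local}.

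\subsection{Modulus of continuity}

For two laws, define
\[
\TV(P,Q)=\sum_i\frac12\int|p_i-q_i|\,dm,\qquad
H(P,Q)=2\Big(\sum_i\int(\sqrt{p_i}-\sqrt{q_i})^2\,dm\Big)^{1/2}.
\]
With this normalization, $H$ is approximately the Euclidean distance between mean vectors when the marginals are nearby unit-variance normals. We call $P$ a \emph{$k$-contamination of $f$} if $\TV(P,P_f)\le k$. On average, at most $k$ of the $n$ observations are then outliers. The modulus of continuity is
\begin{equation}\label{eq:modulus}
\omega(t,k)=\sup\big\{\theta(f')-\theta(f):\ \TV(P,P_f)\le k,\ \TV(Q,P_{f'})\le k,\ H(P,Q)\le t\big\},
\end{equation}
where the supremum is over $f,f'\in\F$ and laws $P,Q$. This is the value of a convex program, and $\omega(\cdot,0)$ is the usual Hellinger modulus. It is nondecreasing in both arguments. Lemma \ref{lem:scale} shows that it is positive for $t>0$ and that
\begin{equation}\label{eq:scale}
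\omega(at,bk)\le ab\,\omega(t,k)\qquad\text{for all }a,b\ge1 .
\end{equation}

\subsection{Our proposed approach}

Let $T$ be a statistic, possibly randomized, and let $\ell\ge0$. We say that the interval $[T,T+\ell]$ has \emph{tolerance} $\zeta$ if
\begin{equation}\label{eq:honest}
P\big(T>\theta(f)\big)\le\alpha_0+\zeta\quad\text{and}\quad P\big(T+\ell<\theta(f)\big)\le\alpha_1+\zeta
\end{equation}
for every $f\in\F$ and every $k$-contamination $P$ of $f$. Let $L(k,\zeta)$ be the infimum of the lengths of all such intervals.

When $\alpha_0=\alpha_1=\alpha/2$, the quantity $L(k,0)$ is the optimal length of an honest equal-tailed $1-\alpha$ CI. In general, $L(k,0)$ is the minimax $(1-\alpha_1)$-quantile of the excess length of a one-sided $1-\alpha_0$ CI, which is the criterion of Armstrong and Koles\'ar (2018). A positive tolerance admits competitors that are only asymptotically honest. It also admits intervals of random length: if the length exceeds $\ell$ with probability at most $\zeta$, resetting it to $\ell$ adds at most $\zeta$ to the tolerance.

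We call an interval \emph{additive} if $T=a+\lambda\sum_ig_i(W_i)$ for constants $a$ and $\lambda\ge0$ and bounded functions $g_i$. Write $V_P=\sum_i\E_Pg_i^2(W_i)$. We propose to minimize $\ell$ subject to a small bound on $\max_i\|g_i\|_\infty$ and
\begin{equation}\label{eq:program}
\E_PT+\lambda z_0\frac{1+V_P}{2}\ \le\ \theta(f)\ \le\ \E_PT+\ell-\lambda z_1\frac{1+V_P}{2}
\end{equation}
for all $f$ and all $k$-contaminations $P$ of $f$. The $z_j$ are increased slightly to absorb the error of the normal approximation. The program is convex in $(a,\lambda,\lambda g_1,\dots,\lambda g_n,\ell)$.

The term $\lambda(1+V_P)/2$ is at least the standard deviation of $T$, and it is affine in $P$. Thus \eqref{eq:program} trades bias against standard deviation at each law separately. Covariate balance needs no special treatment. It removes some laws from $\F$, and hence some constraints from the program.

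\section{Linear estimands: confidence intervals}

\subsection{A finite-sample bound}

Our first result holds for all sample sizes and needs only Assumption \ref{as:convex}.

\begin{thm}\label{thm:finite}
Suppose that Assumption \ref{as:convex} holds. For all $n$, $k$, and $\eta$ with $k^{-1/2}\le\eta\le\eta_0$,
\[
(1-C\eta)\,\omega(\delta,k)\ \le\ L(k,\eta)\ \le\ L(k,-\eta)\ \le\ (1+C\eta)\,\omega(\delta,k).
\]
The upper bound is attained by an additive interval. In particular, $|L(k,0)/\omega(\delta,k)-1|\le Ck^{-1/2}$ for all $k\ge\eta_0^{-2}$.
\end{thm}

The constant does not depend on the sample space, the model, the estimand, or its rate of convergence. Any sequence $k_n\to\infty$, however slow, therefore gives an asymptotically exact bound.

\begin{rem}\label{rem:example}
Some restriction on rare events is necessary. Let $\theta(f)=f\in[0,1]$, and let $W_i$ equal $0$, $1$, and $2$ with probabilities $2.5(1-f)/n$, $2.5f/n$, and $1-2.5/n$. Take $\alpha_0=\alpha_1=0.025$. Since $H^2(P_0,P_1)=20>\delta^2$, the modulus $\omega(\delta,0)$ is a constant smaller than one. However, all observations equal $2$ with probability tending to $e^{-2.5}>0.05$, so $L(0,0)=1$ for large $n$.
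\end{rem}

\subsection{Removing the outlier allowance}

Consider a sequence of models and estimands indexed by $n$, with allowances $k_n\ge0$. The leading case is $k_n=0$.

\begin{assumption}\label{as:stable}
For all fixed $t,K>0$, $\ \omega_n(t,k_n+K)/\omega_n(t,k_n)\to1$.
\end{assumption}

Assumption \ref{as:stable} plays the role of a Lindeberg condition. It says that a bounded number of additional outliers does not matter to first order. The following condition is easier to check.

\begin{assumption}\label{as:prim}
Either (i) $k_n\to\infty$, or (ii) $k_n=0$ and, for all $t,K>0$,
\[
\max_i\Big\|\frac{p_{f',i}-p_{f,i}}{p_{f',i}+p_{f,i}}\Big\|_\infty\to0
\]
uniformly over the pairs $(f,f')$ that are feasible in the definition of $\omega_n(t,K)$. Here $0/0=0$.
\end{assumption}

Assumption \ref{as:prim} implies Assumption \ref{as:stable} for every sequence of convex submodels and every sequence of bounded, nonconstant affine estimands (Lemma \ref{lem:prim}). Section \ref{sec:rdd} verifies part (ii) for RDDs.

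\begin{thm}\label{thm:asy}
Suppose that Assumptions \ref{as:convex} and \ref{as:stable} hold. For every sequence $\zeta_n\to0$, of either sign,
\[
L_n(k_n,\zeta_n)=(1+o(1))\,\omega_n(\delta,k_n).
\]
This length is attained by additive intervals.
\end{thm}

\begin{rem}
A 95\% CI that is not equal-tailed still errs in each direction with probability at most $0.05$. By Theorem \ref{thm:asy} and \eqref{eq:scale}, our equal-tailed interval is asymptotically at most $\Phi^{-1}(0.975)/\Phi^{-1}(0.95)<1.2$ times as long as the shortest honest 95\% CI of any kind.
\end{rem}

\section{Linear estimands: point estimation}

Let $\mathit{MSE}_n=\inf_{\widehat\theta}\sup\E_P(\widehat\theta-\theta(f))^2$, where the supremum is over all $f$ and all $k_n$-contaminations $P$ of $f$. Define
\begin{equation}\label{eq:R}
R_n=\sup_{t>0}\frac{\omega_n^2(t,k_n)}{t^2+4}.
\end{equation}
With the Gaussian modulus in place of $\omega_n$, this is Donoho's (1994) formula for the minimax risk of affine estimators.

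\begin{thm}\label{thm:mse}
Suppose that Assumptions \ref{as:convex} and \ref{as:stable} hold. Then
\[
(0.8-o(1))\,R_n\ \le\ \mathit{MSE}_n\ \le\ (1+o(1))\,R_n .
\]
\end{thm}

The Gaussian proof does not carry over, because the variance of an additive statistic changes across the model. Our estimator averages finitely many solutions of \eqref{eq:program}, with weights computed from their estimated second moments.

\begin{rem}
Suppose that $\omega_n(t,0)\sim A\,(t/(2\sqrt n))^r$ for each $t$, with $0<r<1$. Then $R_n\sim r^r(1-r)^{1-r}A^2n^{-r}/4$, the formula that Donoho and Liu (1991b) derive in their three examples. If instead $\omega_n(t,0)\sim\sigma t/\sqrt n$, then $R_n\sim\sigma^2/n$, and Theorem \ref{thm:asy} returns the length of the usual Wald interval.
\end{rem}

\section{Nonlinear estimands: local efficiency}\label{sec:local}

A global minimax bound cannot measure the value of covariates, since its worst case may be one in which they predict nothing. As in the H\'ajek--Le Cam theory, we need a local bound and a procedure that attains it without knowing the locality. Localization also allows us to handle nonlinear estimands, so we now let $\theta$ be any bounded functional.

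Let $\nu_1,\dots,\nu_J$ be real functions on $\F$ under which the preimage of every interval is convex. Affine functionals and quantiles have this property. Choose estimators $\widehat\nu_j$ and mesh sizes $b_j>0$. All of these may depend on $n$. Define
\begin{align*}
\Nb_n(f)&=\{f'\in\F:\ |\nu_j(f')-\nu_j(f)|\le b_j\text{ for all }j\},\\
\gamma_n&=\frac1n+\sup\sum_{j=1}^J\E_P\Big[1\wedge\frac{|\widehat\nu_j-\nu_j(f)|}{b_j}\Big],
\end{align*}
where the supremum is over all $f$ and all $k_n$-contaminations $P$ of $f$. Let $e_n$ be a number such that, on each $\Nb_n(f)$, the estimand is uniformly within $e_n$ of some affine functional. For affine $\theta$, we take $e_n=0$. Write $L_n(\mathcal G;k,\zeta)$ and $R_n(\mathcal G)$ for the optimal length and for \eqref{eq:R} when the model is restricted to $\mathcal G\subseteq\F$.

\begin{algo}[Locally efficient confidence interval]\label{alg}
Step 1: Draw $U_1,\dots,U_J$ independently and uniformly from $\{0,1/(nJ),\dots,1-1/(nJ)\}$, independently of the data. Step 2: Form the convex cell
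\[
\widehat{\Ce}=\big\{f\in\F:\ \lfloor\nu_j(f)/b_j+U_j\rfloor=\lfloor\widehat\nu_j/b_j+U_j\rfloor\text{ for all }j\big\}.
\]
If it is empty, return $\{0\}$. Step 3: Take an affine functional within $e_n$ of $\theta$ on the cell. Take an additive interval for this functional with tolerance $-\gamma_n$ over the cell, whose length is within a factor $1+1/n$ of the infimum for such intervals. Both choices depend only on the cell. Step 4: Evaluate this interval on the full sample, extend each end by $e_n$, and return the result.
\end{algo}

The random grid makes the selected cell nearly independent of the data, so no sample splitting is needed.

\begin{thm}\label{thm:local}
Suppose that Assumptions \ref{as:convex}(i) and \ref{as:prim} hold, that $\theta$ is bounded, and that $\gamma_n\to0$. The following statements hold uniformly over $f\in\F$ and its $k_n$-contaminations.

(i) Whenever $\gamma_n\le\alpha_0\wedge\alpha_1$, the interval of Algorithm \ref{alg} lies above $\theta(f)$ with probability at most $\alpha_0$ and below it with probability at most $\alpha_1$.

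(ii) For every $\zeta_n\to0$, there is a sequence $\varepsilon_n\to0$ such that, for large $n$ and with probability at least $1-\gamma_n$, its length is at most
\[
(1+\varepsilon_n)\,L_n\big(\Nb_n(f);k_n,\zeta_n\big)+5e_n .
\]

(iii) If $\theta$ is affine, there is a single estimator $\widehat\theta$ such that, for every $A>0$,
\[
\E_P\Big[A\wedge\frac{(\widehat\theta-\theta(f))^2}{R_n(\Nb_n(f))}\Big]\le1+o(1).
\]
\end{thm}

The benchmark in (ii) is an oracle that is told $\Nb_n(f)$ and needs only asymptotic validity there. For affine $\theta$, Theorem \ref{thm:asy} identifies its length as the modulus of $\Nb_n(f)$. In i.i.d.\ models, suitable $\nu_j$ always exist.

\begin{cor}\label{cor:iid}
Consider a fixed i.i.d.\ model on a separable metric space that satisfies Assumption \ref{as:convex}. Let $k_n\to\infty$ and $k_n/n\to0$. There is a single CI, honest over $\F$ for large $n$, with the following property. For every $f$, every weak neighborhood $\mathcal U$ of its distribution in the model, and every $\zeta_n\to0$, its length under $f$ is at most $(1+o(1))L_n(\mathcal U;k_n,\zeta_n)$ with probability tending to one.
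\end{cor}

\section{Covariate adjustment: mean, quantile, and kink designs}\label{sec:rdd}

We return to RDDs and condition on the scores $X_i\in[-1,1]\setminus\{0\}$, with the cutoff at zero. Let $W=(Y,D,Z)$ collect the outcome, treatment, and covariates. With $k_n\to\infty$, Theorem \ref{thm:local} applies to any convex restrictions, including ones that concern only conditional moments. The next assumption allows us to set $k_n=0$.

\begin{assumption}\label{as:rdd}
(i) $W$ takes values in a compact metric space, and $m$ is finite with full support. (ii) $\F$ is a convex set of conditional densities $f(w\mid x)$ that are bounded below by some $c>0$ and are uniformly equicontinuous in $(w,x)$ on each side of the cutoff. (iii) The number of scores in each nonempty open subinterval of $[-1,1]$ tends to infinity.
\end{assumption}

Part (i) allows discrete, continuous, and mixed variables. Part (iii) holds almost surely for i.i.d.\ scores with a positive density. Within part (ii), the researcher may impose any further convex restrictions. Examples are H\"older bounds on conditional means or distribution functions, monotonicity, and continuity at the cutoff of the covariate means, of their derivatives, or of the whole covariate distribution.

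\begin{assumption}\label{as:estimand}
The estimand is $\theta=\Psi(a_1,\dots,a_q)$, where $\Psi$ is continuously differentiable on a compact convex set containing the range of $a=(a_1,\dots,a_q)$. Each $a_l$ is either a bounded affine functional of $f$ or a quantile of the limiting distribution of $Y$ on one side of the cutoff. If quantiles appear, then $Y\in[0,1]$ and $m$ is the product of Lebesgue measure for $Y$ and a measure for $(D,Z)$. Some estimator of $a$ has error $O_p(\rho_n)$ uniformly over $\F$, where $0<\rho_n\to0$.
\end{assumption}

This covers the sharp RDD and RKD, the treatment effect derivative, the quantile RDD, and fuzzy designs with a first stage bounded away from zero. Let $\mathcal B_\varepsilon(f)=\{f'\in\F:\|f'-f\|_\infty\le\varepsilon\}$.

\begin{thm}\label{thm:rdd}
Suppose that Assumptions \ref{as:rdd} and \ref{as:estimand} hold. There is a single CI whose two error probabilities are at most $\alpha_0$ and $\alpha_1$ over all of $\F$, for all large $n$. For every $\varepsilon>0$ and every $\zeta_n\to0$, with probability tending to one uniformly in $f$, its length is at most
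\[
(1+o(1))\,L_n\big(\mathcal B_\varepsilon(f);0,\zeta_n\big)+o(\rho_n).
\]
If $\theta$ is bounded, affine, and not constant, then Assumption \ref{as:estimand} and the term $o(\rho_n)$ can be dropped. In that case, $L_n(\mathcal B_\varepsilon(f);0,\zeta_n)$ is asymptotically equivalent to the modulus $\omega_n(\delta,0)$ of $\mathcal B_\varepsilon(f)$.
\end{thm}

The remainder $o(\rho_n)$ is negligible wherever the local bound is of order $\rho_n$. For $j$-th derivatives in H\"older classes of order $s$, one takes the usual minimax rate $\rho_n=n^{-(s-j)/(2s+1)}$. In the local minimax sense, no regression adjustment, reweighting, or bandwidth rule can then improve on this interval while keeping both error probabilities under control near $f$. For an affine estimand, the value of a covariate or of a balance restriction is the amount by which it reduces the local modulus.

\begin{rem}
The bound is connected to the weights of MSY. Let $B=(Y,Z^\top)^\top$. Suppose that two nearby laws differ in the mean of $B_i$ by $d_i$, and that $B_i$ has nonsingular variance $\Sigma_i$ under their midpoint. To first order, $H^2$ is at least $\sum_id_i^\top\Sigma_i^{-1}d_i$, by the Cauchy--Schwarz inequality. Equality holds for perturbations that are linear in $B_i$, which have the form of MSY's closed-form weights. When the model contains these perturbations, the calculation reduces to a Gaussian one of the kind in Armstrong and Koles\'ar (2018). Restrictions on entire conditional distributions need not permit this reduction, but our theorems still apply to them.
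\end{rem}

\section{Conclusion}

In a convex model, the Hellinger modulus gives the exact first-order length of the best honest equal-tailed or one-sided CI, provided that a bounded number of outliers is immaterial. That condition can always be secured by tolerating a slowly growing number of them. The same modulus gives the MSE within 25\%, and a single procedure attains the local bound throughout the model. For RDDs and RKDs, these results provide a benchmark for all covariate adjustments.

Some limitations remain. We have not determined the exact MSE constant between $0.8$ and $1$. The constant $C$ is not optimized, and \eqref{eq:program} is in general infinite-dimensional, so numerical implementation requires further work. As in all honest nonparametric inference, the smoothness bounds must be supplied by the researcher (Low, 1997).

\section*{References}
\begingroup\small
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

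Armstrong, T. B. and M. Koles\'ar (2018). Optimal inference in a class of regression models. \emph{Econometrica} 86, 655--683.

Calonico, S., M. D. Cattaneo, M. H. Farrell, and R. Titiunik (2019). Regression discontinuity designs using covariates. \emph{Review of Economics and Statistics} 101, 442--451.

Donoho, D. L. (1994). Statistical estimation and optimal recovery. \emph{Annals of Statistics} 22, 238--270.

Donoho, D. L. and R. C. Liu (1991a). Geometrizing rates of convergence, II. \emph{Annals of Statistics} 19, 633--667.

Donoho, D. L. and R. C. Liu (1991b). Geometrizing rates of convergence, III. \emph{Annals of Statistics} 19, 668--701.

Donoho, D. L., R. C. Liu, and B. MacGibbon (1990). Minimax risk over hyperrectangles, and implications. \emph{Annals of Statistics} 18, 1416--1437.

Fan, K. (1953). Minimax theorems. \emph{Proceedings of the National Academy of Sciences} 39, 42--47.

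Huber, P. J. (1965). A robust version of the probability ratio test. \emph{Annals of Mathematical Statistics} 36, 1753--1758.

Huber, P. J. (1968). Robust confidence limits. \emph{Zeitschrift f\"ur Wahrscheinlichkeitstheorie und verwandte Gebiete} 10, 269--278.

Ignatiadis, N. and S. Wager (2022). Confidence intervals for nonparametric empirical Bayes analysis. \emph{Journal of the American Statistical Association} 117, 1149--1166.

Impagliazzo, R., R. Lei, T. Pitassi, and J. Sorrell (2022). Reproducibility in learning. In \emph{Proceedings of the 54th ACM Symposium on Theory of Computing}.

Juditsky, A. B. and A. S. Nemirovski (2009). Nonparametric estimation by convex programming. \emph{Annals of Statistics} 37, 2278--2300.

Le Cam, L. (1986). \emph{Asymptotic Methods in Statistical Decision Theory}. Springer.

Low, M. G. (1997). On nonparametric confidence intervals. \emph{Annals of Statistics} 25, 2547--2554.

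Ma, J., Y. Sasaki, and Z. Yu (2026). Generic covariate adjustment for regression discontinuity designs. arXiv:2609.29249.

Noack, C., T. Olma, and C. Rothe (2021). Flexible covariate adjustments in regression discontinuity designs. arXiv:2107.07942.

Polyanskiy, Y. and Y. Wu (2019). Dualizing Le Cam's method for functional estimation, with applications to estimating the unseens. arXiv:1902.05616.

Rieder, H. (1980). Estimates derived from robust tests. \emph{Annals of Statistics} 8, 106--115.

van Parys, B. P. G. and B. Zwart (2026). Optimal estimators for heavy-tailed mean estimation via convex analysis. arXiv:2606.27899.

\endgroup

\clearpage
\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{S.\arabic{section}}
\renewcommand{\theequation}{S.\arabic{equation}}
\renewcommand{\thelem}{S.\arabic{lem}}

\begin{center}
{\Large\textbf{Supplement to ``Generic Efficiency Bounds for Regression\\ Discontinuity Designs and Other Convex Models''}}
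\end{center}

\noindent\textbf{Notation.} For a pair of laws $(P,Q)$, let $M_i=(P_i+Q_i)/2$ and $r_i=(q_i-p_i)/(q_i+p_i)$, with $0/0=0$. Then
\[
dP_i=(1-r_i)\,dM_i,\qquad dQ_i=(1+r_i)\,dM_i,\qquad \int r_i\,dM_i=0 .
\]
Write $\langle\varphi\rangle=\sum_i\int\varphi_i\,dM_i$, $\ \|r\|=\max_i\|r_i\|_\infty$, and $v=2\langle r^2\rangle^{1/2}$. We have $H^2=8\langle1-\sqrt{1-r^2}\rangle$. Since $x/2\le1-\sqrt{1-x}\le x(1+x)/2$ on $[0,1]$,
\begin{equation}\label{eq:vH}
v\le H\le v\,(1+\|r\|^2)^{1/2}.
\end{equation}
The total variation distance between the two product measures is at most $\TV(P,Q)$. It is also at most $H/2\le v$.

The \emph{enlarged model} $\F^k=\{(f,P):\TV(P,P_f)\le k\}$, with law $P$ and estimand $\theta(f)$, again satisfies Assumption \ref{as:convex}. Its modulus equals $\omega(t,k)$ at $(t,0)$. By the triangle inequality, its modulus at $(t,K)$ is at most $\omega(t,k+K)$.

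\section{Proof of Theorem \ref{thm:finite}}

\begin{lem}\label{lem:scale}
Under Assumption \ref{as:convex}, \eqref{eq:scale} holds, and $\omega(t,k)>0$ for $t>0$.
\end{lem}

\begin{proof}
Take $(f,f',P,Q)$ feasible for $\omega(at,bk)$. First shrink both $(f,f')$ and $(P,Q)$ toward their midpoints by the factor $1/a$. The contamination stays at most $bk$, by convexity of $\TV$. The midpoint $M$ is unchanged, and $r$ becomes $r/a$. Since $x\mapsto1-\sqrt{1-x}$ is convex and vanishes at zero, $H$ is now at most $t$.

Next fix $f_0\in\F$. Mix both parameters with $f_0$, and both laws with $P_{f_0}$, giving weight $1-1/b$ to the latter. The contamination is now at most $k$, and $H$ does not increase because $H^2$ is jointly convex. The two steps divide $\theta(f')-\theta(f)$ by $ab$, which proves \eqref{eq:scale}. Positivity follows because $H\le\sqrt{8n}$ always and $\theta$ is not constant.
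\end{proof}

For a pair of laws and $\eta\in(0,1/2]$, define
\[
G(\eta)=\langle r^2\wedge\eta^2\rangle,\qquad \Delta(\eta)=\langle(|r|-\eta)_+\rangle .
\]
Since $(|x|-\eta)_+\le x^2/(4\eta)$, we have $\Delta(\eta)\le v^2/(16\eta)$.

\begin{lem}\label{lem:clip}
There is a pair $(\widetilde P,\widetilde Q)$ with $\TV(\widetilde P,P)\le\Delta(\eta)$, $\TV(\widetilde Q,Q)\le\Delta(\eta)$, $\|\widetilde r\|\le2\eta$, and $\widetilde v^{\,2}\le4G(\eta)\le v^2$.
\end{lem}

\begin{proof}
Let $\bar r_i$ be $r_i$ clipped to $[-\eta,\eta]$, and let $\widetilde r_i=\bar r_i-\int\bar r_i\,dM_i$. Set $d\widetilde P_i=(1-\widetilde r_i)\,dM_i$ and $d\widetilde Q_i=(1+\widetilde r_i)\,dM_i$. These are probability measures because $|\widetilde r_i|\le2\eta\le1$. Centering reduces the second moment, which gives the bound on $\widetilde v$. Finally, $|\int\bar r_i\,dM_i|=|\int(\bar r_i-r_i)\,dM_i|\le\int(|r_i|-\eta)_+\,dM_i$. Hence $\frac12\langle|r-\widetilde r|\rangle\le\Delta(\eta)$.
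\end{proof}

The next lemma bounds the value of the program \eqref{eq:program}.

\begin{lem}\label{lem:dual}
Suppose that Assumption \ref{as:convex} holds. Let $y_0,y_1>0$, $t=y_0+y_1$, and $\eta\in(0,1/2]$. There are constants
\[
0\le\ell\le\omega\big((1+2\eta)t,\ t^2/(2\eta)\big),\qquad 0\le\lambda\le2\ell/t,\qquad a\in\mathbb R,
\]
and functions with $|g_i|\le2\eta/t$ such that the following holds. With $T=a+\lambda\sum_ig_i(W_i)$ and $V_f=\sum_i\E_fg_i^2$, for all $f\in\F$,
\begin{equation}\label{eq:feas}
\E_fT+\lambda y_0\frac{1+V_f}{2}\le\theta(f)\le\E_fT+\ell-\lambda y_1\frac{1+V_f}{2}.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal G=\{(g_1,\dots,g_n)\in L^\infty(m)^n:|g_i|\le2\eta/t\}$. Define
\[
F(g;f,f')=\sum_i\E_f\Big[g_i+\frac{y_0}{2}g_i^2\Big]+\sum_i\E_{f'}\Big[-g_i+\frac{y_1}{2}g_i^2\Big],
\qquad \Gamma(f,f')=-\inf_{g\in\mathcal G}F(g;f,f').
\]
The function $F$ is affine in $(f,f')$. Hence $\Gamma$ is convex. It is also finite and nonnegative, and $\Gamma(f,f)=0$. It follows that
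\[
\varphi(s)=\sup\{\theta(f')-\theta(f):\Gamma(f,f')\le s\}
\]
is finite, nonnegative, nondecreasing, and concave on $[0,\infty)$. Put $\ell=\varphi(t/2)$.

We first bound $\ell$. For the pair $(P_f,P_{f'})$,
\[
-F(g;f,f')=2\langle rg\rangle-\frac t2\langle g^2\rangle-\frac{y_1-y_0}{2}\langle rg^2\rangle .
\]
Take $g=2\bar r/t$, with $\bar r$ as in Lemma \ref{lem:clip}, and abbreviate $G=G(\eta)$ and $\Delta=\Delta(\eta)$. Then $\langle\bar r^2\rangle=G$, $\ \langle r\bar r\rangle=G+\eta\Delta$, and $|\langle r\bar r^2\rangle|\le\eta(G+\eta\Delta)$. Because $|y_1-y_0|\le t$,
\[
\Gamma(f,f')\ge\frac2t\big\{2(G+\eta\Delta)-G-\eta(G+\eta\Delta)\big\}\ge\frac2t(1-\eta)(G+\eta\Delta).
\]
Thus $\Gamma\le t/2$ implies $4G\le t^2/(1-\eta)$ and $\Delta\le t^2/(2\eta)$. By Lemma \ref{lem:clip} and \eqref{eq:vH}, the clipped pair satisfies $H^2\le t^2(1+4\eta^2)/(1-\eta)\le t^2(1+2\eta)^2$. This gives the stated bound on $\ell$.

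We now construct $T$. Let $\lambda\ge0$ be a supergradient of $\varphi$ at $t/2$. Then $0\le\varphi(0)\le\ell-\lambda t/2$, so $\lambda\le2\ell/t$. For all $(f,f')$, we also have $\theta(f')-\theta(f)\le\varphi(\Gamma)\le\ell+\lambda(\Gamma-t/2)$. Equivalently,
\[
\sup_{f,f'}\inf_{g\in\mathcal G}\big\{\theta(f')-\theta(f)+\lambda F(g;f,f')\big\}\le\ell-\lambda t/2 .
\]
The set $\mathcal G$ is convex and weak-$*$ compact. The function $F$ is convex and weak-$*$ lower semicontinuous in $g$, because $\int g_i^2\,dP_i=\sup_{u\in L^\infty(m)}\int(2ug_i-u^2)\,dP_i$. Fan's (1953) theorem allows the minimum over a compact convex set and the supremum over an arbitrary convex set to be exchanged, for a function that is convex and lower semicontinuous in the first variable and concave in the second. Hence some $g\in\mathcal G$ satisfies $A_0+A_1\le\ell-\lambda t/2$, where
\[
A_0=\sup_f\Big\{\lambda\sum_i\E_f\Big[g_i+\frac{y_0}{2}g_i^2\Big]-\theta(f)\Big\},\qquad
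A_1=\sup_{f}\Big\{\theta(f)+\lambda\sum_i\E_{f}\Big[-g_i+\frac{y_1}{2}g_i^2\Big]\Big\}.
\]
Set $a=-A_0-\lambda y_0/2$. The definition of $A_0$ gives the first inequality in \eqref{eq:feas}. The definition of $A_1$ and the bound on $A_0+A_1$ give the second.
\end{proof}

\begin{lem}\label{lem:upper}
Under Assumption \ref{as:convex}, for all $k\ge0$ and $0<\eta\le\eta_0$, there is an additive interval with tolerance $-\eta$ and length at most $\omega(\delta+C\eta,\,k+C/\eta)$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:dual} to $\F^k$ with $y_j=z_j+C_1\eta$. The constant $C_1$ is chosen below, and we take $\eta_0$ so small that $C_1\eta_0\le1$ and $\eta_0\le(\alpha_0\wedge\alpha_1)/2$. The length has the stated bound. If $\lambda=0$, then \eqref{eq:feas} shows that the interval always covers.

Suppose that $\lambda>0$. Fix an element $(f,P)$ of $\F^k$. Let $S=\sum_i(g_i-\E_Pg_i)$, whose variance $\sigma^2$ is at most $V_P$. By \eqref{eq:feas},
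\[
P\big(T>\theta(f)\big)\le P\big(S>y_0(1+\sigma^2)/2\big).
\]
Let $\sigma_0=z_0\sqrt{\alpha_0/8}$. If $\sigma\le\sigma_0$, Chebyshev's inequality bounds this probability by $4\sigma^2/z_0^2\le\alpha_0/2\le\alpha_0-\eta$. If $\sigma>\sigma_0$, we use $(1+\sigma^2)/2\ge\sigma$ and the Berry--Esseen inequality. The summands of $S$ are bounded by $4\eta/\delta$, so the probability is at most
\[
\Phi(-y_0)+\frac{4\eta}{\delta\sigma_0}\le\alpha_0-C_1\eta\,\phi(z_0+1)+\frac{4\eta}{\delta\sigma_0}.
\]
This is at most $\alpha_0-\eta$ when $C_1$ is large enough. The other tail is treated in the same way.
\end{proof}

\begin{lem}\label{lem:test}
Let $0<\eta\le\eta_0$. If $\|r\|\le2\eta$ and $v\le\delta-C\eta$, then no test $\psi$ satisfies both $\E_P\psi\le\alpha_0+\eta$ and $\E_Q(1-\psi)\le\alpha_1+\eta$.
\end{lem}

\begin{proof}
Let $\kappa=(1-\alpha_0-\alpha_1)/2$, and take $\eta_0<\kappa/2$. If $v\le\kappa$, the two error probabilities of any test sum to at least $1-\kappa>\alpha_0+\alpha_1+2\eta$.

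Suppose that $\kappa<v\le\delta$. The log-likelihood ratio is $\Lambda=\sum_i\Lambda_i$, where $\Lambda_i=\log\{(1+r_i)/(1-r_i)\}$. Since $|r_i|\le1/2$, we have $|\Lambda_i-2r_i|\le|r_i|^3$. Integrating against $(1\mp r_i)\,dM_i$ shows that $\Lambda$ has mean $-v^2/2+O(\eta)$ under $P$ and $v^2/2+O(\eta)$ under $Q$. Its variance is $v^2(1+O(\eta))$ under both laws, and its summands are $O(\eta)$. All constants depend only on $(\alpha_0,\alpha_1)$. By the Berry--Esseen inequality, the distribution functions of $(\Lambda+v^2/2)/v$ under $P$ and of $(\Lambda-v^2/2)/v$ under $Q$ are uniformly within $C_2\eta$ of $\Phi$.

Let $s=(\delta-v)/2\in[C\eta/2,\delta/2]$ and $x=v(z_0-s)-v^2/2$. Then
\[
P(\Lambda>x)\ge\Phi(-z_0+s)-C_2\eta,\qquad Q(\Lambda\le x)\ge\Phi(-z_1+s)-C_2\eta .
\]
Since $\Phi(-z_j+s)\ge\alpha_j+s\phi(\delta)$, these probabilities exceed $\alpha_0+\eta$ and $\alpha_1+\eta$ when $C$ is large enough. The conclusion follows from the Neyman--Pearson inequality
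\[
e^x\E_P\psi+\E_Q(1-\psi)\ge e^xP(\Lambda>x)+Q(\Lambda\le x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Since $\eta^2\ge1/k$, we have $1/\eta\le\eta k$. By Lemma \ref{lem:upper} and \eqref{eq:scale}, there is an additive interval with tolerance $-\eta$ and length at most $(1+C\eta/\delta)(1+C\eta)\,\omega(\delta,k)$.

For the lower bound, let $C$ be the constant of Lemma \ref{lem:test}, and put $k'=k-\delta^2/(16\eta)\ge k(1-\delta^2\eta/16)$. Suppose that $[T,T+\ell]$ has tolerance $\eta$ and that $\ell<\omega(\delta-C\eta,k')$. Choose a feasible $(f,f',P,Q)$ with $\theta(f')-\theta(f)>\ell$. Lemma \ref{lem:clip} turns $(P,Q)$ into a pair of $k$-contaminations $(\widetilde P,\widetilde Q)$ of $(f,f')$ with $\|\widetilde r\|\le2\eta$ and $\widetilde v\le\delta-C\eta$.

Consider the test that rejects when $T>\theta(f)$. It rejects with probability at most $\alpha_0+\eta$ under $\widetilde P$. If it does not reject, then $T+\ell<\theta(f')$, which has probability at most $\alpha_1+\eta$ under $\widetilde Q$. This contradicts Lemma \ref{lem:test}. Therefore, by \eqref{eq:scale},
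\[
L(k,\eta)\ge\omega(\delta-C\eta,k')\ge(1-C\eta/\delta)(1-\delta^2\eta/16)\,\omega(\delta,k).
\]
Enlarging $C$ and reducing $\eta_0$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:asy}}

In this section and the next, we replace $\F_n$ by $\F_n^{k_n}$. This preserves Assumptions \ref{as:convex} and \ref{as:stable}, so we may take $k_n=0$. Write $\omega_n(t)=\omega_n(t,0)$.

\begin{lem}\label{lem:pairs}
Suppose that Assumptions \ref{as:convex} and \ref{as:stable} hold, and fix $t>0$. Every subsequence has a further subsequence along which there are $f_n,f_n'\in\F_n$ and pairs $(\widetilde P_n,\widetilde Q_n)$ such that
\[
\frac{\theta(f_n')-\theta(f_n)}{\omega_n(t)}\to1,\qquad \TV(\widetilde P_n,P_{f_n})+\TV(\widetilde Q_n,P_{f_n'})\to0,\qquad\|\widetilde r_n\|\to0,
\]
and $t\ge\widetilde v_n\to v_*$ for some $v_*\in[0,t]$.
\end{lem}

\begin{proof}
On $(0,t]$, the function $w_n(s)=\omega_n(s)/\omega_n(t)$ is nondecreasing and bounded by one, and $w_n(s)/s$ is nonincreasing. Along a subsequence, $w_n$ converges pointwise to a function $w$ with the same properties. Such a function is continuous on $(0,t]$, and $w(t)=1$. Let $t_*=\inf\{s:w(s)=1\}$. Take $s_n=t_*$ if $t_*>0$, and otherwise let $s_n\downarrow0$ so slowly that $w_n(s_n)\to1$. Choose $f_n,f_n'$ with $H(P_{f_n},P_{f_n'})\le s_n$ and $\{\theta(f_n')-\theta(f_n)\}/\omega_n(t)\to1$.

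We claim that $\Delta_n(\eta)\to0$ for each fixed $\eta$. If $t_*=0$, this follows from $\Delta_n(\eta)\le s_n^2/(16\eta)$. Suppose that $t_*>0$, and let $\eta'\le\eta$. Clipping at $\eta'$ costs a contamination of at most $K=t^2/(16\eta')$ and produces a pair with $H^2\le4G_n(\eta')(1+4\eta'^2)$. Suppose that this bound were at most $s^2$, for some $0<s<t_*$, along a subsequence. Assumption \ref{as:stable} would then give
\[
1\le\lim\frac{\omega_n(s,K)}{\omega_n(t)}=w(s)<1,
\]
which is impossible. Hence $\liminf4G_n(\eta)\ge\liminf4G_n(\eta')\ge t_*^2/(1+4\eta'^2)$. Let $\eta'\downarrow0$ and recall that $4\langle r_n^2\rangle\le t_*^2$. We obtain
\[
2\eta\,\Delta_n(\eta)\le\langle(r_n^2-\eta^2)_+\rangle=\langle r_n^2\rangle-G_n(\eta)\to0,
\]
which proves the claim.

Now let $\eta_n\downarrow0$ so slowly that $\Delta_n(\eta_n)\to0$. Apply Lemma \ref{lem:clip}, and pass to a subsequence along which $\widetilde v_n$ converges.
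\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:asy}]
Fix $\eta\le\eta_0$. For large $n$, we have $\zeta_n\ge-\eta$. Lemma \ref{lem:upper} then gives an additive interval with tolerance $\zeta_n$ whose length is at most
\[
\omega_n(\delta+C\eta,C/\eta)\le(1+C\eta/\delta)(1+o(1))\,\omega_n(\delta).
\]
Letting $\eta\downarrow0$ proves the upper bound.

Next fix $\varepsilon\in(0,\delta\wedge1)$. Suppose that, along a subsequence, there are intervals with tolerance $\zeta_n$ and length at most $(1-\varepsilon)\omega_n(\delta-\varepsilon)$. Apply Lemma \ref{lem:pairs} with $t=\delta-\varepsilon$. The test that rejects when $T>\theta(f_n)$ has error probabilities at most $\alpha_0+o(1)$ and $\alpha_1+o(1)$ under $\widetilde P_n$ and $\widetilde Q_n$. This contradicts Lemma \ref{lem:test} with a fixed $\eta\le\eta_0\wedge(\varepsilon/C)$. By \eqref{eq:scale}, it follows that $\liminf L_n(0,\zeta_n)/\omega_n(\delta)\ge(1-\varepsilon)(1-\varepsilon/\delta)$. Let $\varepsilon\downarrow0$.
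\end{proof}

\section{Proof of Theorem \ref{thm:mse}}

Rescale $\theta$ so that $R_n=1$.

\medskip
\noindent\textbf{Lower bound.} Both $\omega_n(t)$ and $t/\omega_n(t)$ are nondecreasing in $t$. Hence, for $A\ge1$, restricting the supremum in \eqref{eq:R} to $[1/A,A]$ reduces it by a factor of at most $1+4/A^2$. By compactness and \eqref{eq:scale}, every subsequence has a further subsequence and a fixed $t\in[1/A,A]$ for which
\[
\liminf\frac{\omega_n^2(t)}{t^2+4}\ge\frac1{1+4/A^2}.
\]

Take the pairs of Lemma \ref{lem:pairs} for this $t$, and let $f_{n,u}=\{(1-u)f_n+(1+u)f_n'\}/2$ for $|u|\le1$. Uniformly in $u$, the law $P_{f_{n,u}}$ is within total variation distance $o(1)$ of the product of the measures $(1+u\widetilde r_i)\,d\widetilde M_i$. Under $\widetilde M$, Lindeberg's theorem gives $\sum_i\widetilde r_i\to_d\mathrm N(0,v_*^2/4)$, and Chebyshev's inequality gives $\sum_i\widetilde r_i^{\,2}\to_pv_*^2/4$. Therefore,
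\[
\sum_i\log(1+u\widetilde r_i)=u\sum_i\widetilde r_i-\frac{u^2v_*^2}{8}+o_p(1).
\]
These experiments thus converge to that of one observation from $\mathrm N(uv_*/2,1)$ with $|u|\le1$.

We use two known results. First, the minimax risk is lower semicontinuous under convergence of experiments (Le Cam, 1986, Chapter 7). This applies because estimators of $u$ may be confined to $[-1,1]$, where squared error is bounded and continuous. Second, the minimax MSE for a unit-variance normal mean in $[-\tau,\tau]$ is at least $0.8\,\tau^2/(1+\tau^2)$ (Donoho, Liu, and MacGibbon, 1990).

It follows that the minimax MSE for $u$ is at least $0.8/(1+v_*^2/4)-o(1)$. This also holds when $v_*=0$, since the limiting risk is then one. The estimand $\theta(f_{n,u})$ is affine in $u$ with slope $(1+o(1))\,\omega_n(t)/2$, and $v_*\le t$. Hence $\mathit{MSE}_n\ge(0.8-o(1))\,\omega_n^2(t)/(t^2+4)$. Letting $A\to\infty$ proves the lower bound.

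\medskip
\noindent\textbf{Upper bound.} Fix $\varepsilon>0$. Every nonnegative unit vector in $\mathbb R^2$ is strictly smaller, in both coordinates, than $1+\varepsilon$ times some strictly positive unit vector. By compactness, finitely many such vectors $u_1,\dots,u_N$ suffice. Write $u_j=(2,t_j)^\top/(t_j^2+4)^{1/2}$.

For each $j$, apply Lemma \ref{lem:dual} with $y_0=y_1=t_j/2$ and $\eta=\eta_n$. By Assumption \ref{as:stable} and \eqref{eq:scale}, we can let $\eta_n\downarrow0$ so slowly that $\ell_j\le\kappa_n(t_j^2+4)^{1/2}$ for all $j$, where $\kappa_n\to1$. Define
\[
\widehat\theta_j=T_j+\frac{\ell_j}{2},\qquad s_j=\lambda_j\sqrt{V_{j,f}},\qquad \beta_j=\frac{\kappa_n(t_j^2+4)^{1/2}-t_js_j}{2}.
\]
The standard deviation of $\widehat\theta_j$ is at most $s_j$. By \eqref{eq:feas} and $(1+V)/2\ge\sqrt V$, its absolute bias is at most $\beta_j$. The vector $x_j=(\beta_j,s_j)^\top$, which depends on $f$, is thus nonnegative and satisfies $u_j^\top x_j=\kappa_n$. In particular, it is bounded uniformly in $f$ and $n$.

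Let $x_*$ be the point of smallest norm in the convex hull of $x_1,\dots,x_N$. If $x_*\ne0$, then $\|x_*\|\le x_*^\top x_j/\|x_*\|$ for every $j$. Choosing $j$ with $x_*/\|x_*\|\le(1+\varepsilon)u_j$ gives
\[
\|x_*\|\le(1+\varepsilon)\,u_j^\top x_j=(1+\varepsilon)\kappa_n .
\]
Let $w=w(x_1,\dots,x_N)$ minimize $\|\sum_jw_jx_j\|^2+\varepsilon\|w\|^2$ over the unit simplex. The minimizer is unique, and hence continuous in its arguments. The triangle inequality, applied to biases and to standard deviations, gives
\begin{equation}\label{eq:oracle}
\E_f\Big(\sum_jw_j\widehat\theta_j-\theta(f)\Big)^2\le\Big\|\sum_jw_jx_j\Big\|^2\le(1+\varepsilon)^2\kappa_n^2+\varepsilon .
\end{equation}

It remains to estimate the weights. Let $\widehat V_j=\sum_ig_{j,i}^2(W_i)$ and $\widehat s_j=\lambda_j\widehat V_j^{1/2}$. The variance of $\widehat V_j$ is at most $(2\eta_n/t_j)^2V_{j,f}$, and $\lambda_j\le2\ell_j/t_j$ is bounded. Hence
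\[
\E_f(\widehat s_j-s_j)^2\le(2\lambda_j\eta_n/t_j)^2\to0 .
\]
The plug-in weights $\widehat w$ therefore satisfy $\widehat w-w\to_p0$ uniformly in $f$. Each $\widehat\theta_j-\theta(f)$ has bounded bias, bounded variance, and uniformly bounded independent summands, so its fourth moment is bounded. By the Cauchy--Schwarz inequality, $\sum_j(\widehat w_j-w_j)(\widehat\theta_j-\theta(f))\to0$ in mean square, uniformly in $f$. Together with \eqref{eq:oracle}, this shows that $\sum_j\widehat w_j\widehat\theta_j$ has maximal MSE at most $(1+\varepsilon)^2+\varepsilon+o(1)$. Letting $\varepsilon\downarrow0$ completes the proof. \qed

\section{Proofs of Theorem \ref{thm:local} and Corollary \ref{cor:iid}}

\begin{lem}\label{lem:prim}
Under Assumptions \ref{as:convex}(i) and \ref{as:prim}, every sequence of convex submodels with bounded, nonconstant affine estimands satisfies Assumption \ref{as:stable}.
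\end{lem}

\begin{proof}
In case (i), \eqref{eq:scale} bounds the ratio in Assumption \ref{as:stable} by $1+K/k_n$.

In case (ii), take $(f,f',P',Q')$ feasible for $\omega_n(t,K)$. Let $(M,r,v)$ refer to $(P_f,P_{f'})$, and let $(M',r',v')$ refer to $(P',Q')$. By assumption, $\|r\|\le\pi_n$ for a sequence $\pi_n\to0$ that does not depend on the pair. We also have $\TV(M,M')\le K$ and $v'\le t$. By the Cauchy--Schwarz inequality,
\begin{align*}
v^2=\sum_i(\E_{f'}-\E_f)(2r_i)&\le\sum_i(\E_{Q'}-\E_{P'})(2r_i)+8K\pi_n\\
&=4\sum_i\int r_ir_i'\,dM_i'+8K\pi_n\le t\,(v^2+4K\pi_n^2)^{1/2}+8K\pi_n .
\end{align*}
Thus $v\le t+o(1)$, and \eqref{eq:vH} gives $H(P_f,P_{f'})\le t+o(1)$ uniformly. In any convex submodel, it follows that $\omega_n(t,K)\le\omega_n(t+o(1),0)\le(1+o(1))\,\omega_n(t,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Given the offsets $U$, let $\Ce_U(f)$ be the cell that contains $f$. It is convex and is contained in $\Nb_n(f)$. There are only countably many cells, so the algorithm is measurable. For real $x$ and $x'$, the offsets $u$ with $\lfloor x+u\rfloor\ne\lfloor x'+u\rfloor$ form an arc of length $1\wedge|x-x'|$ in $\mathbb R/\mathbb Z$. This arc has probability at most $(1\wedge|x-x'|)+1/(nJ)$ under the distribution of $U_j$. By the union bound,
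\begin{equation}\label{eq:cell}
\Pr\big(\widehat{\Ce}\ne\Ce_U(f)\big)\le\gamma_n .
\end{equation}

Given $U$, the cell $\Ce_U(f)$ is nonrandom. The extended interval attached to it therefore has error probabilities at most $\alpha_j-\gamma_n$ for $\theta(f)$. Adding \eqref{eq:cell} proves (i).

For a cell $\Ce$, let $\ell_n(\Ce)$ be the length chosen in Step 3. Let $\bar L_n(\Ce)$ be the optimal length over $\Ce$, with tolerance $\zeta_n$, for the affine functional chosen there. Both are zero if this functional is constant on $\Ce$. Otherwise, Lemma \ref{lem:prim} and Theorem \ref{thm:asy} show that $\ell_n(\Ce_n)/\bar L_n(\Ce_n)\to1$ along every sequence of cells. The convergence is therefore uniform, so $\ell_n(\Ce)\le(1+\varepsilon_n)\bar L_n(\Ce)$ for all cells and some $\varepsilon_n\to0$.

Any interval for $\theta$ over $\Nb_n(f)$ becomes an interval for the affine functional over $\Ce_U(f)$ once each end is extended by $e_n$. Hence $\bar L_n(\Ce_U(f))\le L_n(\Nb_n(f);k_n,\zeta_n)+2e_n$. On the event $\widehat{\Ce}=\Ce_U(f)$, the length of the reported interval is thus at most
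\[
(1+\varepsilon_n)\big\{L_n(\Nb_n(f);k_n,\zeta_n)+2e_n\big\}+2e_n .
\]
This proves (ii) once $\varepsilon_n\le1/2$.

For (iii), attach to each cell $\Ce$ an estimator with maximal MSE at most $(1+o(1))R_n(\Ce)$. Theorem \ref{thm:mse} provides one, and the $o(1)$ term is uniform over cells by the same argument. Report the estimator attached to $\widehat{\Ce}$. Since $R_n(\Ce_U(f))\le R_n(\Nb_n(f))$, the truncated risk is at most $1+o(1)+A\gamma_n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iid}]
On a separable metric space, the weak topology on probability measures is generated by the integrals of countably many continuous functions $\varphi_1,\varphi_2,\dots$ with values in $[0,1]$. Let $\nu_j(f)=\E_f\varphi_j(W_1)$, let $\widehat\nu_j$ be the sample mean, and use a common mesh $b$. Then
\[
\gamma_n\le\frac1n+\frac Jb\Big(\frac1{\sqrt n}+\frac{k_n}{n}\Big).
\]
This tends to zero if $J\to\infty$ and $b\to0$ slowly enough. For fixed $f$ and $\mathcal U$, we then have $\Nb_n(f)\subseteq\mathcal U$ for large $n$. Apply Theorem \ref{thm:local} with $e_n=0$.
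\end{proof}

\section{Proof of Theorem \ref{thm:rdd}}

Let $\varpi$ be a common modulus of continuity for the densities on each side of the cutoff. We measure distance in $(w,x)$ by the sum of the distances in $w$ and in $x$.

We first verify Assumption \ref{as:prim}(ii). Fix $t,K,\varepsilon>0$. Suppose that a pair $(f,f')$ feasible for $\omega_n(t,K)$ has $\|r\|>\varepsilon$. Then $|f-f'|>2c\varepsilon$ at some point $(w,X_i)$. By equicontinuity, there is a radius $u>0$, depending only on $\varepsilon$, with the following property: $|f-f'|>c\varepsilon$ on the ball of radius $u$ around $w$, for all $x$ within $u$ of $X_i$ on the same side of the cutoff. By compactness and full support, balls of radius $u$ have $m$-measure bounded away from zero.

The marginals of $P_f$ and $P_{f'}$ therefore differ by at least some $\kappa=\kappa(\varepsilon)>0$ in total variation at $N$ indices. By Assumption \ref{as:rdd}(iii), $N\to\infty$ uniformly in the location of $X_i$. After $K$-contamination, the total variation distances at these indices sum to at least $\kappa N-2K$. Each is at most the corresponding Hellinger distance, so by the Cauchy--Schwarz inequality they sum to at most $\sqrt N\,t/2$. This is impossible for large $n$. Hence Assumption \ref{as:prim}(ii) holds.

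Next we localize. For $u>0$, cover the range of $W$ by finitely many balls $A$ of radius $u$. Cover each side of the cutoff by finitely many nondegenerate intervals $I$ of length at most $u$. Let $N_I$ be the number of scores in $I$, and define
\[
\nu_{A,I}(f)=\frac1{N_I\,m(A)}\sum_{i:X_i\in I}P_{f,i}(A).
\]
This functional is affine. Its sample analogue is unbiased, with variance at most $1/(N_Im(A)^2)\to0$. Give each of these coordinates the mesh $u$, and let $u=u_n\to0$ so slowly that their total contribution to $\gamma_n$ tends to zero. Every $f'\in\Nb_n(f)$ then satisfies
\[
\|f'-f\|_\infty\le\epsilon_n:=u_n+2\varpi(3u_n)\to0 .
\]
In particular, $\Nb_n(f)\subseteq\mathcal B_\varepsilon(f)$ for large $n$, uniformly in $f$. If $\theta$ is affine, the conclusions now follow from Theorem \ref{thm:local} with $e_n=0$, together with Lemma \ref{lem:prim} and Theorem \ref{thm:asy}. Here we use that a nonconstant affine $\theta$ is nonconstant on $\mathcal B_\varepsilon(f)$, because $\F$ is convex and uniformly bounded.

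For nonlinear $\theta$, let $\varpi_\Psi$ be the modulus of continuity of $\nabla\Psi$ in the maximum norm, and put
\[
\kappa_n=\epsilon_n+\varpi(\sqrt{\rho_n})+\varpi_\Psi(\sqrt{\rho_n}),\qquad b_n=\sqrt{\rho_n}\wedge\frac{\rho_n}{\sqrt{\kappa_n}} .
\]
Add $a_1,\dots,a_q$ to the coordinates, each with mesh $b_n$. For a quantile, the preimage of an interval is defined by linear inequalities on the distribution function at its endpoints, and so it is convex. Since $b_n/\rho_n\to\infty$, we still have $\gamma_n\to0$.

It remains to bound $e_n$. Let $f'\in\Nb_n(f)$, and suppose that $a_l$ is the $\tau$-th quantile on one side of the cutoff. Write $y=a_l(f)$ and $y'=a_l(f')$. Let $h_f$ and $F_f$ denote the limiting density and distribution function of $Y$ on that side. Then
\[
\tau-F_{f'}(y)=\int_y^{y'}h_{f'}(s)\,ds=h_f(y)(y'-y)+O\big(b_n\{\epsilon_n+\varpi(b_n)\}\big).
\]
The density $h_f(y)$ is bounded away from zero. Hence $a_l(f')$ is within $O(b_n\kappa_n)$ of $y+\{\tau-F_{f'}(y)\}/h_f(y)$, which is affine in $f'$. Moreover,
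\[
\Psi(a(f'))=\Psi(a(f))+\nabla\Psi(a(f))^\top\{a(f')-a(f)\}+O(b_n\kappa_n).
\]
All remainders are uniform in $f$ and $f'$. We may therefore take $e_n=O(b_n\kappa_n)=O(\rho_n\sqrt{\kappa_n})=o(\rho_n)$, and Theorem \ref{thm:local} completes the proof. \qed

\end{document}
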